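\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{Diffusion and cutoff in interacting lattice fermion systems\\ measured repeatedly at a finite interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Frequent measurement of all occupation numbers makes the motion of lattice fermions classical. Yamaga showed that on a fixed lattice, as the interval $t$ between measurements tends to zero, the outcomes converge to the symmetric simple exclusion process (SSEP), whatever the potential and the interaction. We keep $t$ fixed and let the side $N$ of the lattice tend to infinity. We treat interacting fermions in a bounded ergodic potential in any dimension $d$. We prove that small density waves in the outcomes obey the diffusion equation with a constant $D>0$, and that the outcomes have a total variation cutoff after $dN^2\log N/(8\pi^2D)$ measurements. The interval must satisfy a non-resonance condition. This holds below an explicit threshold and, for $d=1$ and potentials with finitely many values, outside a set of Hausdorff dimension zero. The constant $D$ is strictly smaller than the SSEP value $t^2/4$ unless the fermions are free and the potential is constant, and we compute the first correction.
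\end{abstract}

\section{Introduction}
A quantum system that is measured often moves slowly, and in the limit of infinitely frequent measurements it stops. This is the quantum Zeno effect \cite{MS}. Motion reappears if the total time grows as the interval $t$ between measurements shrinks \cite{FL}. Yamaga \cite{Y} studied this regime for fermions on a ring of $N$ sites whose configuration is measured. For fixed $N$ and $t\to0$, the law of the outcome after $\tau/t^2$ measurements converges to that of the SSEP with exchange rate $1/4$ at time $\tau$. The limit depends neither on the potential nor on the interaction. The SSEP also appears for strong dephasing and strong continuous monitoring \cite{CB,BJS}, and a general theorem on the jump processes of the strong measurement limit is proved in \cite{BBC}.

These limits do not describe a large system measured at a given rate. The expansion in \cite{Y} needs $t\|H\|\ll1$, and $\|H\|$ is proportional to the volume. At fixed $t$, a positive fraction of the particles move between two measurements, and their moves interfere. The outcomes still form a Markov chain, but its transition probabilities are squared many-body amplitudes and are not given by local jump rates. Diffusion at a finite rate of monitoring or dephasing is an active subject in physics; see for example \cite{ACB,EP}.

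In this paper we fix $t$ and take $N\to\infty$. We show that at long times the outcomes behave like an SSEP whose rate per measurement is a constant $D$ given by a variational formula. Small density waves decay according to the diffusion equation, at all amplitudes down to nearly the size of the equilibrium fluctuations. The initial state is forgotten abruptly, after
\[ (1+o(1))\,\frac{d}{8\pi^2D}\,N^2\log N \]
measurements. The value $t^2/4$ suggested by \cite{Y} is the first term of $D$. The next term depends on the potential, the interaction and the density.

For the SSEP itself, this mixing time was found by Lacoin \cite{L} on the circle. Higher dimensions were treated recently by Hermon, Kozma and Salez \cite{HKS} and by Chen \cite{C}. Those results concern the SSEP, in which the mean density satisfies a closed equation. With interaction our chain has no such equation, and its current is not a discrete gradient. We know of no published determination of its mixing time, even up to a constant factor.

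The main new tool is Lemma \ref{key}, which bounds the Dirichlet form of the SSEP by the entropy produced in one measurement. It is modelled on the detectability lemma \cite{AALV}, which is a Hilbert space inequality. The current is treated by the non-gradient method of Varadhan and Quastel \cite{V,Q,KL}; see \cite{FM} for classical lattice gases with disorder and \cite{FGW} for a quantitative theory. We also use the two-scale splitting of entropy \cite{GOVW}, the decay of R\'enyi divergences under a logarithmic Sobolev inequality \cite{CLL}, and Wilson's choice of the slowest mode as a test statistic \cite{W}.

\section{Lattice fermion system on the torus}
Let $\T_N=(\Z/N\Z)^d$. Let $a_x^*,a_x$ be fermion creation and annihilation operators, and $n_x=a_x^*a_x$. A bond $b=\{x,y\}$ is a pair of nearest neighbours, and $b_\mu=\{0,e_\mu\}$ for $1\le\mu\le d$. The Hamiltonian is
\[ H=\sum_{b=\{x,y\}}(h_b+\lambda n_xn_y)+\sum_xv(x)n_x,\qquad h_b=-\tfrac12(a_x^*a_y+a_y^*a_x). \]
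For $d=1$ this is the Hamiltonian of \cite{Y}. The potential takes values in a compact set $I\subset\mathbb R$ of diameter $v_*$. It is the restriction to $\{1,\dots,N\}^d$ of a sample from a stationary ergodic law $\mathbb P$ on $\Omega=I^{\Z^d}$. For $d\ge2$ we assume that $\mathbb P$ is invariant under reflections and permutations of the coordinates. Constant and i.i.d.\ potentials are allowed, and for $d=1$ so are periodic and quasi-periodic ones. By the ergodic theorem, for almost every $v$ the average over $\T_N$ of the translates of every $\phi\in C(\Omega)$ converges to $\E\phi$. We fix such a $v$.

Let $|\eta\rangle$, $\eta\in\{0,1\}^{\T_N}$, be the occupation basis. We measure the configuration at times $0,t,2t,\dots$. The outcomes $\eta(0),\eta(1),\dots$ form a Markov chain with kernel
\[ K(\eta,\eta')=|\langle\eta'|e^{-itH}|\eta\rangle|^2 . \]
Since $H$ is real in this basis, $K$ is symmetric. We restrict the chain to the set $\Sigma_N$ of configurations with $\rho_NN^d$ particles, where $\rho_N\to\rho\in(0,1)$, and put $\chi=\rho(1-\rho)$. The uniform average on $\Sigma_N$ is written $\av{\cdot}$. Let $\eta^b$ be $\eta$ with the two occupations in $b$ exchanged, and put
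\[ \nabla_bf(\eta)=f(\eta^b)-f(\eta),\qquad \cE(f)=\sum_b\av{(\nabla_bf)^2},\qquad \Ent f=\av{f\log f}-\av f\log\av f. \]

We use two known inequalities. Take a box with sides in $[\ell,2\ell]$ and the uniform measure on its configurations of a fixed density $\rho'$. With $C=C(d)$,
\begin{equation}\label{lsi}
\operatorname{Var}\psi\le C\ell^2\,\cE(\psi),\qquad \Ent\psi^2\le C\ell^2\log\frac1{\rho'(1-\rho')}\,\cE(\psi),
\end{equation}
where $\cE$ runs over the bonds of the box. They follow from the spectral gap and the logarithmic Sobolev inequality \cite[Theorem 5]{LY} of the Bernoulli--Laplace model, by comparison along paths \cite{DSC,Q}.

Next we introduce observables on $\Z^d$. Let $\Lambda_r=\{-r,\dots,r\}^d$. Let $\cB_r$ consist of the number-conserving observables in $\Lambda_r$ that are continuous functions of $v|_{\Lambda_r}$, with norm $\sup_v\|A(v)\|$. Let $\cB$ be the algebra of sums $\sum_rA_r$ with $A_r\in\cB_r$ and $\|A_r\|=O(r^{-m})$ for every $m$. A family in $\cB$ is \emph{bounded} if these estimates are uniform. The translation $\tau_x$ acts on both the operator and the potential. Let $\cP_Y$ be the non-selective measurement of the $n_y$, $y\in Y$, and let $\cP$ be that of all sites. Thus $\cP A$ is the diagonal part of $A$. The diagonal elements $\cC=\cP\cB$ are functions of $(v,\eta)$.

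Write $\cL=i[H,\cdot]$ and $\alpha_s=e^{s\cL}$, so that $K=\cP\alpha_t$ on diagonal observables. Let $\alpha^\Lambda_s$ be generated by the terms of $H$ inside $\Lambda$. The Lieb--Robinson bound for fermions \cite{NSY} and Duhamel's formula give, for every $u>0$ and for $s$ in a bounded set,
\begin{equation}\label{lr}
\|\alpha_s(A)-\alpha_s^{\Lambda_{r'}}(A)\|\le C_u(1+r)^d\|A\|e^{-u(r'-r)}\qquad(A\in\cB_r,\ r'\ge r).
\end{equation}
The same holds on the torus when $2r'+1<N$. Hence $\alpha_s$ and $\cL$ preserve $\cB$. We place an element of $\cB$ on the torus by dropping its terms with $r\ge N/4$. Identities in $\cB$ then hold up to errors that are $O(N^{-m})$ for every $m$, which we omit in Step 3 below.

For $\varphi\in\cC$ we have $\cL\varphi=-i\sum_bh_b\nabla_b\varphi$. In particular,
\begin{equation}\label{cont}
\cL n_x=\sum_\mu(\tau_{x-e_\mu}j_\mu-\tau_xj_\mu),\qquad j_\mu=-ih_{b_\mu}(n_0-n_{e_\mu}).
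\end{equation}
Let $\omega=\omega_\rho$ be the diagonal product state of density $\rho$, and put $\bE=\E\,\omega$. The state $\omega$ is $\alpha_s$-invariant and is a trace on $\cB$. The self-adjoint elements of $\cB$ generate a real Hilbert space $\cH$ with inner product
\[ (A,B)=\sum_x\E\big[\omega(A\,\tau_xB)-\omega(A)\,\omega(\tau_xB)\big]. \]
Translations act trivially on $\cH$, and $\alpha_s$ is an orthogonal group. With $W=\int_0^t\alpha_s\,ds$ we define
\begin{equation}\label{D}
D=\frac1{2\chi}\inf_\varphi\|W(j_1+\cL\varphi)\|_\cH^2,
\end{equation}
where $\varphi$ runs over the real local elements of $\cC$.

Finally we state the non-resonance condition. We call $t>0$ \emph{regular} if, for some site $z$,
\begin{equation}\label{reg}
\inf\big\{|\cP(\alpha_t(n_z)h_{b_1})(v,\eta)|:\ v\in\Omega,\ \eta_0\ne\eta_{e_1}\big\}>0 .
\end{equation}
The quantity in \eqref{reg} is half the modulus of the matrix element of $\alpha_t(n_z)$ between $\eta$ and $\eta^{b_1}$. By symmetry the condition then holds for every $b_\mu$ with a suitable $z$. By complex conjugation it holds for $-t$.

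\begin{lem}\label{regular}
\begin{itemize}
\item[(a)] Every $t<t_0:=[d(4d+v_*+2d|\lambda|)]^{-1}$ is regular.
\item[(b)] If $d=1$ and $I$ is finite, then for every $\lambda$ all $t>0$ outside a closed set of Hausdorff dimension zero are regular.
\item[(c)] Let $t>0$, and suppose that $d=1$ or $tv_*<\pi$. Then $t$ is regular for all sufficiently small $|\lambda|$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Take $z=0$. The matrix element of $\cL n_0$ has modulus $1/2$. This operator is a sum of $2d$ currents, and $\|\cL j_\mu\|\le2d+\frac12(v_*+2d|\lambda|)$. So $\|\cL^2n_0\|\le1/t_0$, and the matrix element of $\alpha_t(n_0)$ has modulus at least $\frac t2(1-t/t_0)$.

(b) Put $F_\sigma(t)=\cP(\alpha_t(n_0)h_{b_1})(\sigma)$, where $\sigma=(v,\eta)$ ranges over the compact set in \eqref{reg}. The union $\mathcal Z$ of the zero sets of these functions is closed. Counting nested commutators gives $\|\cL^kn_0\|\le C^kk!$, so $F_\sigma$ is real analytic. Also $F_\sigma'(0)\neq0$, and all derivatives are continuous in $(t,\sigma)$.

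Fix $T$. By compactness there are $m$ and $c>0$ with the following property. For each $\sigma$, the interval $[0,T]$ splits into a bounded number of intervals, on each of which some derivative of order at most $m$ of $\operatorname{Re}F_\sigma$ or $\operatorname{Im}F_\sigma$ has modulus at least $c$. By Rolle's theorem and Lagrange interpolation, for small $\eps$ the set $\{|F_\sigma|\le\eps\}\cap[0,T]$ is covered by a bounded number of intervals of length $C\eps^{1/m}$.

If $\sigma=\sigma'$ on $\Lambda_r$, then $|F_\sigma-F_{\sigma'}|\le C_ue^{-ur}$ by \eqref{lr}. Hence $\mathcal Z\cap[0,T]$ is covered by $C(2|I|)^{2r+1}$ intervals of length $C_ue^{-ur/m}$. Its dimension is at most $2m\log(2|I|)/u$, and $u$ is arbitrary.

(c) By \eqref{lr}, the infimum in \eqref{reg} is continuous in $\lambda$, so let $\lambda=0$. The matrix element then has modulus $|U_{z,0}U_{z,e_1}|$, where $U$ is the one-particle propagator. Take $z=(r,\dots,r)$ and $y\in\{0,e_1\}$, and write $z-y=(m_1,\dots,m_d)$. Expand $U_{z,y}$ in the hopping. A path of $n$ steps contributes $(it/2)^n/n!$ times the mean of $e^{-it\bar v}$. Here $\bar v$ is the time average of $v$ along the path, with uniformly distributed jump times.

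The weights $(t/2)^n/n!$ sum to $\prod_\mu\sum_l(t/2)^{m_\mu+2l}/(l!\,(m_\mu+l)!)$. So the shortest paths carry all but a fraction $O(1/r)$ of the total weight. If $tv_*<\pi$, their mean phase factor has modulus at least $\cos(tv_*/2)$. If $d=1$, there is only one shortest path and $\operatorname{Var}\bar v=O(1/r)$, so the modulus tends to $1$. In both cases a large $r$ gives \eqref{reg}.
\end{proof}

\section{Diffusion and cutoff from repeated measurement}
Let $n_{\rm mix}(\eps)$ be the least $n$ such that, for every $\eta\in\Sigma_N$, the law $K^n(\eta,\cdot)$ is within $\eps$ of uniform in total variation. For $k\in\Z^d\setminus\{0\}$ put
\[ X_k(\eta)=N^{-d}\sum_xe^{2\pi ik\cdot x/N}\eta_x . \]
We say that a function $f$ on $\Sigma_N$ has \emph{level} $\theta$ if $0\le f\le e^{\theta N^d}$ and $\av f\le1$. We write $P_f$ for the (sub-probability) law of the chain with initial density $f$. A density wave of amplitude $A\gg N^{-d/2}$ corresponds to a level of order $A^2$.

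\begin{thm}\label{main}
Let $t$ be regular. Then $D>0$, and the following hold for almost every $v$.
\begin{itemize}
\item[(i)] For every $k\neq0$, $T,\eps>0$ and $\delta\in(0,\frac14)$ there is $\theta_0>0$ such that
\[ P_f\Big(\max_{n\le TN^2}\big|X_k(\eta(n))-e^{-4\pi^2D|k|^2n/N^2}X_k(\eta(0))\big|>\eps\sqrt\theta\Big)=O(N^{-\delta}), \]
uniformly in $\theta\in[N^{\delta-d},\theta_0]$ and in $f$ of level $\theta$.
\item[(ii)] For every $\eps\in(0,1)$,
\[ \lim_{N\to\infty}\frac{n_{\rm mix}(\eps)}{N^2\log N}=\frac d{8\pi^2D}. \]
\item[(iii)] Put $\Delta=\E(v(e_1)-v(0))^2+2(2d-1)\lambda^2\rho(1-\rho)$. Then $D\le t^2/4$, with equality if and only if $\Delta=0$. As $t\to0$,
\[ D=\frac{t^2}4-\frac{\Delta}{48}\,t^4+O(t^6). \]
\end{itemize}
\end{thm}

The proof has five steps. Constants $c,C$ may depend on $d,I,\lambda,t,\rho$, and $N$ is always large.

\paragraph{Step 1: entropy produced by one measurement.}
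\begin{lem}\label{key}
There is $c_0>0$ such that for all $f\ge0$, $\kappa\in(0,\frac12]$ and $q=1+\kappa$,
\begin{align}
\Ent Kf+c_0\,\cE(\sqrt{Kf})&\le\Ent f+\tfrac1{40}c_0\,\cE(\sqrt f),\label{k1}\\
\av{(Kf)^q}+c_0\kappa\,\cE((Kf)^{q/2})&\le\av{f^q}+\tfrac1{40}c_0\kappa\,\cE(f^{q/2}).\label{k2}
\end{align}
\end{lem}
\begin{proof}
We first prove
\begin{equation}\label{k0}
\cE(\sqrt{Kf})\le\tfrac1{640}\cE(\sqrt f)+C(\Ent f-\Ent Kf).
\end{equation}
We may assume $\av f=1$. Let $p=f/|\Sigma_N|$, regarded as a diagonal density matrix. Put $\sigma=e^{-itH}pe^{itH}$ and $p'=\cP\sigma=Kp$. In terms of the von Neumann entropy, $\Ent f-\Ent Kf=S(p')-S(\sigma)$.

For a large $R$ put
\[ m_x=\alpha_{-t}^{x+\Lambda_R}(n_x),\qquad \sigma_x=\cP_{(x+\Lambda_R)^c}\,\sigma . \]
Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. We have
\[ \|[\sqrt{p'},m_x]\|_2^2=\sum_{\eta,\eta'}|\langle\eta'|m_x|\eta\rangle|^2\big(\sqrt{p'(\eta)}-\sqrt{p'(\eta')}\big)^2 . \]
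So \eqref{reg} and \eqref{lr} give $\cE(\sqrt{Kf})\le C\sum_x\|[\sqrt{p'},m_x]\|_2^2$, with $C$ independent of $R$.

The map $\sigma\mapsto\|[\sqrt\sigma,m_x]\|_2^2$ is convex, by the theorem of Wigner and Yanase \cite{WY}. The state $\sigma_x$ is an average of conjugates of $\sigma$ by products of the unitaries $1-2n_y$, $y\notin x+\Lambda_R$. These commute with $m_x$. Therefore
\begin{equation}\label{split}
\|[\sqrt{p'},m_x]\|_2\le2\|\sqrt{p'}-\sqrt{\sigma_x}\|_2+\|[\sqrt\sigma,m_x]\|_2 .
\end{equation}

Consider the first term. Expanding the inequality $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$ in the two eigenbases gives $\|\sqrt{p'}-\sqrt{\sigma_x}\|_2^2\le S(\sigma_x\|p')$. Let $x_l+\Lambda_R$, $l=1,2,\dots$, be disjoint boxes, and let $Y_l$ be the union of the first $l$. Relative entropy decreases under quantum channels \cite{Li}. Applying $\cP_{(x_l+\Lambda_R)^c}$ to the $l$th term below, we get
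\[ S(p')-S(\sigma)\ge\sum_lS(\cP_{Y_{l-1}}\sigma\,\|\,\cP_{Y_l}\sigma)\ge\sum_lS(\sigma_{x_l}\|p'). \]
The boxes $x+\Lambda_R$ can be sorted into $(4R+1)^d$ families of disjoint boxes. Hence
\[ \sum_x\|\sqrt{p'}-\sqrt{\sigma_x}\|_2^2\le(4R+1)^d\,(S(p')-S(\sigma)). \]

The second term in \eqref{split} equals $\|[\sqrt p,\alpha_t(m_x)-n_x]\|_2$, since $p$ commutes with $n_x$. By \eqref{lr}, $\|\alpha_t^{x+\Lambda_{2R}}(m_x)-n_x\|\le Ce^{-R}$. Enlarge the box one layer at a time up to radius $N/4$, and then pass to the whole torus. This gives
\[ \alpha_t(m_x)-n_x=\sum_{r\ge2R}A_{x,r},\qquad\|A_{x,r}\|\le Ce^{-r/3}, \]
where $A_{x,r}$ conserves the particle number and is supported in a cube $B_{x,r}\ni x$ of side at most $Cr$. The average of $\sqrt p$ over the permutations of $B_{x,r}$ commutes with $A_{x,r}$. So the first inequality in \eqref{lsi} gives
\[ \|[\sqrt p,A_{x,r}]\|_2^2\le Cr^2e^{-2r/3}\sum_{b\subset B_{x,r}}\av{(\nabla_b\sqrt f)^2}. \]
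By Minkowski's inequality,
\[ \Big(\sum_x\|[\sqrt\sigma,m_x]\|_2^2\Big)^{1/2}\le C\sum_{r\ge2R}r^{1+d/2}e^{-r/3}\ \cE(\sqrt f)^{1/2}. \]
Taking $R$ large proves \eqref{k0}, and hence \eqref{k1}.

For \eqref{k2}, apply \eqref{k0} to $f+s$ and integrate over $s>0$ against $m(ds)=\pi^{-1}\sin(\pi\kappa)s^{\kappa-1}ds$. This measure satisfies $\int m(ds)/(a+s)=a^{\kappa-1}$. Taylor's formula of second order, applied to $f(\eta')$ around $Kf(\eta)$, then gives
\[ \kappa q\int[\Ent(f+s)-\Ent(Kf+s)]\,m(ds)=\av{f^q}-\av{(Kf)^q}. \]
For $a>b\ge0$, the integral $\int(\sqrt{a+s}-\sqrt{b+s})^2m(ds)$ lies between $\frac14$ and $1$ times $(a-b)^2a^{\kappa-1}$. So does $(a^{q/2}-b^{q/2})^2$. The two are therefore equal up to a factor $4$, and \eqref{k2} follows with $c_0=1/(4C)$.
\end{proof}

We record a consequence. Let $\av f=1$ and $Z_n=\Ent K^nf+c_0\cE(\sqrt{K^nf})$. Since $\cE(\sqrt f)\le2dN^d$, iterating \eqref{k1} gives $Z_N\le2\Ent f+1$. By \eqref{k1} and \eqref{lsi}, $Z_{n+1}\le(1-cN^{-2})Z_n$. Thus
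\begin{equation}\label{crude}
\Ent K^nf\le C(1+\Ent f)\,e^{-cn/N^2}.
\end{equation}
This already gives $n_{\rm mix}(\eps)=O(N^2\log N)$, for every potential with values in $I$.

\paragraph{Step 2: decomposition of the current.}
A \emph{form} is a family $\xi=(\xi_b)$ of real functions in $L^2=L^2(\bE)$ with $\xi_{b+x}=\tau_x\xi_b$. We identify it with $(\xi_{b_\mu})_\mu\in(L^2)^d$. It is \emph{closed} if $\sum_b\bE(\xi_bg_b)=0$ for every finite family of local $g_b\in\cC$ with $\sum_b\nabla_bg_b=0$. For $p\in\mathbb R^d$ and a real local $\varphi\in\cC$ put
\[ \xi^{p,\varphi}_b=\nabla_b\sum_x\big((p\cdot x)\eta_x+\tau_x\varphi\big). \]
By translation invariance, $\bE(\xi^{p,\varphi}_{b_\mu}\eta_0)=\chi p_\mu$. The next lemma is Varadhan's theorem on closed forms \cite{V,KL}. We need it for an arbitrary ergodic potential, so we give a proof, using his cut-off argument.

\begin{lem}\label{closed}
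Every closed form lies in the closure of $\{\xi^{p,\varphi}\}$.
\end{lem}
\begin{proof}
For finite $A\subset\Z^d$ let $\psi_A=\prod_{x\in A}(\eta_x-\rho)/\sqrt\chi$. These form an orthonormal basis for $\omega$, and $\nabla_b\psi_A=\psi_{A^b}-\psi_A$. Put $\xi_b(A)=\omega(\xi_b\psi_A)\in L^2(\mathbb P)$. By closedness, the sum of $\xi_b(A)$ along a closed path of exchanges vanishes. Hence $\xi_b(A)=\Psi(A^b)-\Psi(A)$ for some $L^2(\mathbb P)$-valued function $\Psi$. It suffices to approximate the part of $\xi$ with $|A|=k$, for each $k\ge1$.

Let $\Psi^x(A)$ be $\Psi(A)$ minus the mean of $\Psi$ over the $k$-subsets of $x+\Lambda_L$. Then $\Psi^x(A)=\tau_x\Psi^0(A-x)$, and \eqref{lsi} gives
\begin{equation}\label{poinc}
\sum_{A\subset\Lambda_L}\E\,\Psi^0(A)^2\le CL^{d+2}.
\end{equation}
Take a nonzero $\vartheta\ge0$ in $C_c^\infty((-1,1)^d)$. Put
\[ \vartheta_L(A)=\prod_{y\in A}\vartheta(y/L),\qquad z_L=\sum_x\vartheta(x/L)^k,\qquad \varphi_L=z_L^{-1}\sum_A\vartheta_L(A)\Psi^0(A)\psi_A . \]
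Approximating the finitely many coefficients of $\varphi_L$ by local continuous functions of $v$ shows that $\xi^{0,\varphi_L}$ lies in the closure. Its coefficient at $(b,A)$ is
\[ \xi_b(A)\,z_L^{-1}\sum_x\vartheta_L(A^b-x)+r_{L,b}(A),\qquad r_{L,b}(A)=z_L^{-1}\sum_x\big(\vartheta_L(A^b-x)-\vartheta_L(A-x)\big)\Psi^x(A). \]
The factor multiplying $\xi_b(A)$ is at most $1$ by H\"older's inequality and tends to $1$. So the first term converges to $\xi$ in $L^2$.

Only terms with $A\subset x+\Lambda_L$ and $A\cap b\ne\emptyset$ contribute to $r_{L,b}(A)$. The Schwarz inequality, stationarity and \eqref{poinc} give
\[ \sum_A\E\,r_{L,b}(A)^2\le CL^{-d-2}\cdot2k\sum_{A\subset\Lambda_L}\E\,\Psi^0(A)^2\le C. \]
Let the form $r$ be a weak limit point of $r_L$. Fix a $k$-set $A_0$. Let $b=\{y,y+e_\mu\}$, $y\in A$ and $y+e_\mu\notin A$. The difference $\Psi^x(A)-\Psi^x(A_0)$ depends on neither $x$ nor $L$. By \eqref{poinc}, the average of $|\Psi^x(A)|$ over the contributing $x$ is $O(L)$ in $L^2(\mathbb P)$. Taylor's formula now gives
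\[ r_{L,b}(A)=\frac1{Lz_L}\sum_x(\vartheta^{k-1}\partial_\mu\vartheta)(-x/L)\,\Psi^x(A_0)+O(1/L)\quad\text{in }L^2(\mathbb P). \]
The sign is reversed if $y\notin A$ and $y+e_\mu\in A$. So $r_b(A)=\pm R_\mu$, with $R_\mu$ independent of $y$ and $A$. For $k\ge2$, square summability over $A$ forces $R_\mu=0$. For $k=1$, $R_\mu$ is translation invariant and hence constant, so $r=\xi^{p,0}$ for some $p$. A closed subspace is weakly closed, and the lemma follows.
\end{proof}

We now connect forms with the quantum dynamics. For self-adjoint $B\in\cB$, the diagonal part of $H$ does not contribute to $\cP\cL B$, and $h_b$ connects only $\eta$ and $\eta^b$. Hence
\begin{equation}\label{div}
\cP\cL B=\sum_b\nabla_bg_b[B],\qquad g_b[B]=\operatorname{Im}\cP(h_bB).
\end{equation}
If $B\in\cB_r$, then $g_b[B]=0$ unless $b\subset\Lambda_r$. We call a family $(g_b)$ \emph{rapidly decreasing} if $g_b=\sum_{r:\,b\subset\Lambda_r}g_{b,r}$ with diagonal $g_{b,r}\in\cB_r$ and $\max_b\|g_{b,r}\|=O(r^{-m})$ for every $m$. The family in \eqref{div} is of this kind. Put
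\[ g^\sharp_\nu=\sum_y\tau_{-y}g_{b_\nu+y}\in\cC,\qquad\xi[B]=\sum_b\bE(\xi_bg_b[B]). \]
For every form, $\sum_b\bE(\xi_bg_b)=\sum_\nu\bE(\xi_{b_\nu}g_\nu^\sharp)$. In particular $\xi[B]$ is continuous in $\xi$.

Let $\xi=\xi^{p,\varphi}$ and $\zeta=p\cdot j+\cL\varphi$. In $\cH$ we have $\zeta=-i\sum_\mu h_{b_\mu}\xi_{b_\mu}$, and terms on different bonds are orthogonal. Thus $\|\zeta\|_\cH=\frac12\|\xi\|$, and in particular $\|j_1\|_\cH^2=\chi/2$. Define
\[ \ell(A)=\sum_x\E\operatorname{Cov}_\omega\big((p\cdot x)n_x+\tau_x\varphi,\ A\big). \]
Then $\ell(A)=\ell(\cP A)$ and $\ell(\nabla_bg)=\bE(\xi_bg)$. The invariance of $\omega$, \eqref{cont} and a summation by parts give
\begin{equation}\label{pair}
\xi[B]=\ell(\cL B)=-(\zeta,B).
\end{equation}

Let $W_2=\int_0^t(t-s)\alpha_s\,ds$, so that $\cL W_2=W-t$. Let $\zeta'=p'\cdot j+\cL\varphi'$. Since $\cP\zeta'=0$, we have $\cP W\zeta'=\cP\cL W_2\zeta'$. Complex conjugation in the occupation basis changes the signs of $\zeta$ and $\zeta'$ and turns $\alpha_s$ into $\alpha_{-s}$. So $(\zeta,\alpha_s\zeta')$ is even in $s$, and \eqref{pair} becomes
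\begin{equation}\label{sym}
\xi[W_2\zeta']=-\tfrac12(W\zeta,W\zeta').
\end{equation}
Put $w_\mu=\cP Wj_\mu$. This is the mean charge carried across $b_\mu$ between two measurements.

\begin{lem}\label{fd}
For every $\mu$ and $\eps>0$ there are a real local $\varphi\in\cC$ and a real rapidly decreasing family $(g_b)$ such that
\[ w_\mu+D(\eta_{e_\mu}-\eta_0)+(K-1)\varphi=\sum_b\nabla_bg_b,\qquad\sum_\nu\bE(g_\nu^\sharp)^2\le\eps^2 . \]
\end{lem}
\begin{proof}
We have $\cP W\cL\varphi=(K-1)\varphi$. So the identity holds for every family
\[ g_b=g_b[W_2(j_\mu+\cL\varphi)]+D\eta_01_{b=b_\mu}+g_b^0, \]
where $(g^0_b)$ is finite, real and local, with $\sum_b\nabla_bg_b^0=0$. The corresponding $g^\sharp$ form an affine subspace of $(L^2)^d$. Suppose that $0$ is not in its closure. Then some form $\xi$ satisfies $\sum_b\bE(\xi_bg_b)=1$ for all these families. It follows that $\xi$ is closed and that $\xi[W_2\cL\varphi]=0$ for all $\varphi$.

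By Lemma \ref{closed}, $\xi=\lim\xi^{p_n,\varphi_n}$. Then $p_n\to p$ with $\chi p_\nu=\bE(\xi_{b_\nu}\eta_0)$, and $p_n\cdot j+\cL\varphi_n$ converges to some $\zeta\in\cH$. Identity \eqref{sym} passes to the limit. It shows that $W\zeta$ is orthogonal to all $W\cL\varphi$. Hence $W\zeta=\Pi W(p\cdot j)$, where $\Pi$ projects onto the orthogonal complement of these vectors. The lattice symmetries and \eqref{D} give $(\Pi Wj_\nu,Wj_\mu)=2\chi D\delta_{\mu\nu}$. Thus
\[ \sum_b\bE(\xi_bg_b)=-\tfrac12(W\zeta,Wj_\mu)+D\chi p_\mu=0, \]
which is a contradiction.
\end{proof}

\begin{lem}\label{ell}
Let $g\in\cC$ be real. For all $p$, $\varphi$ and $\mu$,
\[ |\bE(\xi^{p,\varphi}_{b_\mu}g)|\le C_g\,\|W(p\cdot j+\cL\varphi)\|_\cH . \]
For $t\le t_0/2$ and $g$ in a bounded family, $C_g\le C/t$ with $C$ independent of $t$.
\end{lem}
\begin{proof}
Write $b=b_\mu$, and take $z$ as in \eqref{reg}. Put $m=\alpha_t(n_z)$ and $\phi=1_{\{\eta^b\ne\eta\}}\,g/\cP(mh_b)$. The denominator is bounded away from zero, so $\phi\in\cC$. A direct computation gives $\cP[h_b\phi,m]=\nabla_bg$. Let $A$ be the self-adjoint part of $[\alpha_{-t}(h_b\phi),n_z]$. Then $\cP A=0$ and $\cP\alpha_tA=\nabla_bg$. By \eqref{pair},
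\[ \bE(\xi_bg)=\ell(\alpha_tA-A)=\ell(\cL WA)=-(W^*\zeta,A). \]
Since $W^*=\alpha_{-t}W$, we may take $C_g=\|A\|_\cH$. For $t\le t_0/2$ take $z=0$. Then $t^{-1}\cP(mh_b)$ is a bounded family, of modulus at least $1/8$ where $\eta^b\neq\eta$. So $t\phi$ and $tA$ are bounded families.
\end{proof}

With $p=e_1$ and $g=\eta_0$, the left side in Lemma \ref{ell} is $\chi$. This proves $D>0$.

\paragraph{Step 3: the diffusion equation.}
From now on $\delta\in(0,\frac14)$ is fixed, $N^{\delta-d}\le\theta\le1$, and $f$ has level $\theta$. We call an event \emph{negligible} if its $P_f$-measure is $O(N^{-\delta})$, uniformly in $\theta$ and $f$.

Suppose that changing $\eta_x$ changes a real function $\Phi$ on $\{0,1\}^{\T_N}$ by at most $c_x$. Then, outside a negligible event,
\begin{equation}\label{static}
|\Phi(\eta(n))-\omega_{\rho_N}(\Phi)|\le\Big(\theta N^d\sum_xc_x^2\Big)^{1/2}\qquad\text{for all }n\le TN^2.
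\end{equation}
Indeed, by McDiarmid's inequality \cite{M} the bound fails with $\omega_{\rho_N}$-probability at most $2e^{-2\theta N^d}$. Moreover $K^nf\le e^{\theta N^d}$ and $\omega_{\rho_N}(\Sigma_N)\ge(N^d+1)^{-1}$.

\begin{lem}\label{fk}
Let $G_b$ be real functions on $\{0,1\}^{\T_N}$, depending on $N$. Suppose that $\|G_b\|_\infty\le B$, and that for each $x$ the sum over $b$ of the largest change of $G_b$ under a change of $\eta_x$ is at most $B$. Put
\[ V=N^{-1-d}\sum_b\nabla_bG_b,\qquad\Gamma(\eta)=N^{-d}\sum_b\big(G_b(\eta)^2+G_b(\eta^b)^2\big). \]
For fixed $B$, $T$ and $\eps\in(0,1)$, outside a negligible event,
\[ \Big|\sum_{l<n}V(\eta(l))\Big|\le\sqrt\theta\Big(3\eps+\frac2{c_0\eps N^2}\sum_{l<n}\Gamma(\eta(l))\Big)\qquad\text{for all }n\le TN^2 . \]
\end{lem}
\begin{proof}
We use a Feynman--Kac estimate in $L^q$ with $q$ close to $1$. Put
\[ L=\log^2N,\qquad\kappa=\frac L{\theta N^d},\qquad q=1+\kappa,\qquad s=\frac L{\eps\sqrt\theta},\qquad\beta=sN^{-1-d}. \]
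Then $\beta^2N^d=\kappa L/(\eps N)^2$, which is both $o(\kappa)$ and $o(N^{-2})$. Let
\[ \Theta=sV-\frac{2\beta^2N^d}{c_0\kappa}\Gamma,\qquad u=e^{\min(\Theta,1)}. \]
Both $|\nabla_b(sV)|$ and $|\nabla_b\Theta|$ are at most $C\beta$, where constants may now depend on $B$ and $\eps$.

For $h\ge0$ write $\psi=h^{q/2}$, $F=\av{\psi^2}$ and $E=\cE(\psi)$, and put $Z(h)=F+c_0\kappa E$. We have $\av{sV\psi^2}=\beta\sum_b\av{G_b\nabla_b(\psi^2)}$. Young's inequality gives
\[ \av{\Theta\psi^2}\le\tfrac14c_0\kappa E . \]
The same summation by parts, applied to $sV\psi^2$ in place of $\psi^2$, gives
\[ \av{(sV)^2\psi^2}\le C\beta N^{d/2}\av{(sV)^2\psi^2}^{1/2}E^{1/2}+C\beta^2N^dF . \]
So $\av{(sV)^2\psi^2}\le C\beta^2N^d(E+F)$. The second term of $\Theta$ is $O(L/N^2)$. Hence $\av{\Theta^2\psi^2}\le o(\kappa)E+o(N^{-2})F$.

Since $u^q\le1+q\Theta+C\Theta^2$ and $q\le3/2$, we obtain
\[ \av{(uh)^q}\le(1+o(N^{-2}))F+(\tfrac38+o(1))c_0\kappa E,\qquad\cE((uh)^{q/2})\le9E+C\beta^2N^dF . \]
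Inserting these in \eqref{k2} gives $Z(K(uh))\le(1+N^{-2})Z(h)$.

Let $h_0=f$ and $h_{n+1}=K(uh_n)$. Then $Z(h_0)\le CN^de^L$. So for $n\le TN^2$,
\[ \int\prod_{l<n}u(\eta(l))\,dP_f=\av{h_n}\le Z(h_n)^{1/q}\le e^{2L}. \]
By Markov's inequality and a union bound over $n$, we have $\sum_{l<n}\min(\Theta(\eta(l)),1)\le3L$ for all $n\le TN^2$, outside a negligible event. Since $\omega_{\rho_N}(V)=0$, \eqref{static} gives $|sV(\eta(l))|\le CL/N\le1$. So the minimum can be dropped. Divide by $s$, and repeat the argument with $-G_b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Write $e(x)=e^{2\pi ik\cdot x/N}$, $z_\mu=e(e_\mu)-1$, $\hat A=N^{-d}\sum_xe(x)\tau_xA$ and $X=X_k$. By \eqref{cont}, $(K-1)X=\sum_\mu z_\mu\hat w_\mu$. Take $\varphi_\mu$ and $(g^\mu_b)$ from Lemma \ref{fd}, and put $\tilde X=X+\sum_\mu z_\mu\hat\varphi_\mu$. Then
\[ (K-1)\tilde X=-\gamma_NX+N^{-1-d}\sum_b\nabla_bG_b,\qquad\gamma_N=D\sum_\mu|z_\mu|^2, \]
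where
\[ G_{b_\nu+x}=e(x)\,\tau_x\sum_{\mu,y}Nz_\mu\,e(-y)\,\tau_{-y}g^\mu_{b_\nu+y}=2\pi i\,e(x)\sum_\mu k_\mu\,\tau_x(g^\mu)^\sharp_\nu+O(1/N). \]
The real and imaginary parts of $G_b$ satisfy the assumptions of Lemma \ref{fk}. By the ergodic property of $v$, both satisfy $\limsup_N\omega_{\rho_N}(\Gamma)\le C_k\eps^2$. By \eqref{static}, $\Gamma(\eta(l))\le2C_k\eps^2$ outside a negligible event, provided that $\theta\le\theta_0$ and $\theta_0$ is small. The partial sums of the last term in $(K-1)\tilde X$ are therefore at most $C_{k,T}\,\eps\sqrt\theta$.

Consider the martingale with increments $\tilde X(\eta(l+1))-K\tilde X(\eta(l))$. Given $\eta(l)=\eta$, the variance of an increment is the variance of $\alpha_t\tilde X$ in the vector $|\eta\rangle$. Since $|\eta\rangle$ is an eigenvector of $\tilde X$, it is also the variance of
\[ \alpha_t\tilde X-\tilde X=\sum_\mu z_\mu\,\big(W(j_\mu+\cL\varphi_\mu)\big)^{\wedge}. \]
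This is $O(N^{-2-d})$, because $|\eta\rangle$ is a product state. By Doob's inequality, the martingale exceeds $\eps\sqrt\theta$ before time $TN^2$ on an event of measure $O(N^{-d}/\theta)=O(N^{-\delta})$.

Finally, by \eqref{static}, $\tilde X-X$ varies by only $O(\sqrt\theta/N)$ along the trajectory. Outside a negligible event we thus have
\[ X(\eta(n))=X(\eta(0))-\gamma_N\sum_{l<n}X(\eta(l))+R_n,\qquad\max_{n\le TN^2}|R_n|\le C_{k,T}\,\eps\sqrt\theta . \]
Solving this recursion gives $|X(\eta(n))-(1-\gamma_N)^nX(\eta(0))|\le2\max_l|R_l|$. Now $N^2\gamma_N\to4\pi^2D|k|^2$, and $|X(\eta(0))|\le2\sqrt\theta$ by \eqref{static}. Since $\eps$ is arbitrary, (i) follows.
\end{proof}

\paragraph{Step 4: cutoff.}
The error in (i) is measured by the level. To iterate (i) over a time of order $N^2\log N$, we show that the level decays as fast as the squared amplitude of the slowest wave.

On functions of $x\in\T_N$ we use the norm $\|\phi\|^2=N^{-d}\sum_x|\phi(x)|^2$. Divide the torus into $M^d$ boxes with sides $\lfloor N/M\rfloor$ or $\lceil N/M\rceil$. Let $\Pi_M$ be the averaging over these boxes, and put $Q(\eta)=\|\Pi_M(\eta-\rho_N)\|^2$. The standard lower bound for binomial probabilities shows that a given vector of particle numbers in the boxes has uniform probability at least
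\begin{equation}\label{binom}
(N^d+1)^{-M^d}\exp\Big(-\frac{N^dQ}{\rho_N(1-\rho_N)}\Big).
\end{equation}
The same bound holds for any partition into a bounded number of sets.

\begin{lem}\label{smooth}
For every $\eps\in(0,1)$ there are $M$ and $\theta_1>0$ with the following property. Suppose that $\eps\theta\le\theta'\le\theta_1$, and that $P_f(Q(\eta(n))>\theta')\le N^{-\delta/2}$ for all $n\le N^2$. Then $K^{N^2}f$ has mass at most $(\log N)^{-3}$ on the set where it exceeds $\exp(4\theta'N^d/\chi)$.
\end{lem}
\begin{proof}
This time put $L=\sqrt{\log N}$, $\kappa=L/(\theta N^d)$ and $q=1+\kappa$. Let
\[ f_n=K^nf,\qquad F_n=\av{f_n^q},\qquad E_n=\cE(f_n^{q/2}). \]
Then $f_n^\kappa\le e^L$, and $F_n$ is nonincreasing with $F_0\le e^L$. We claim that
\[ F_{N^2}\le\exp(2\kappa\theta'N^d/\chi). \]
By Markov's inequality, the claim bounds the mass in question by $\exp(-2\kappa\theta'N^d/\chi)\le e^{-\eps L}$, which suffices.

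Suppose that the claim fails, and let $n\le N^2$. Apply Jensen's inequality to $\log f_n^{-\kappa}$ under the probability density $f_n^q/F_n$. Since $\av{f_n}\le1$, this gives
\[ \av{f_n^q\log(f_n^q/F_n)}\ge\kappa^{-1}F_n\log F_n\ge2\chi^{-1}\theta'N^dF_n . \]
We bound the left side from above by conditioning on the particle numbers in the boxes. Since $F_n\ge1$, the set $\{Q>\theta'\}$ contributes at most $2\theta N^de^LN^{-\delta/2}=o(\theta'N^d)$. On $\{Q\le\theta'\}$, all box densities lie in $[\rho/2,(1+\rho)/2]$ if $\theta_1$ is small. There, by \eqref{lsi} and tensorization, the conditional entropies contribute at most $C(N/M)^2E_n$. By \eqref{binom}, the particle numbers contribute at most $(\chi^{-1}+o(1))\theta'N^dF_n$. Hence
\[ \kappa E_n\ge c\,\eps M^2LN^{-2}F_n, \]
with $c$ independent of $M$.

Put $Z_n=F_n+c_0\kappa E_n$. Since $E_0\le2dN^dF_0$, iterating \eqref{k2} gives $Z_N\le2F_0$. By \eqref{k2} and the last display, $Z_{n+1}\le(1-c\eps M^2LN^{-2})Z_n$. So $F_{N^2}\le2e^L\exp(-c\eps M^2L/2)$. This is less than $1$ if $M$ is large, a contradiction.
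\end{proof}

Put $\gamma=4\pi^2D$ and $Y=(\sum_{|k|=1}|X_k|^2)^{1/2}$.

\begin{lem}\label{step}
There is $C_*=C_*(\rho,\gamma)\ge1$ such that for every integer $T\ge2$ there is $\theta_0>0$ with the following property. Let $\theta\le\theta_0$ and $y\le2\sqrt\theta$, and let $f$ be supported in $\{Y\le y\}$. Then there is $f'\le K^{TN^2}f$ of level
\[ C_*(e^{-2\gamma T}y^2+e^{-4\gamma T}\theta) \]
with $\av{f'}\ge\av f-(\log N)^{-3}$.
\end{lem}
\begin{proof}
Take $M$ from Lemma \ref{smooth} with $\eps=e^{-4\gamma T}$. Let $\Pi'_m$ be the projection onto the Fourier modes $|k|\le m$. All statements below hold outside a negligible event.

Apply \eqref{static} to the linear statistics given by a $\frac12$-net of the unit sphere in the range of $\Pi'_m$. This yields
\begin{equation}\label{net}
\|\Pi'_m(\eta(0)-\rho_N)\|\le2\sqrt\theta .
\end{equation}
The normalized indicator $\phi$ of a box satisfies $\|(1-\Pi'_m)\phi\|^2\le C_M/m$. So \eqref{static} also gives
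\[ \|\Pi_M(1-\Pi'_m)(\eta(n)-\rho_N)\|^2\le C_M\theta/m. \]
Choose $m$ large, and apply part (i) with a small error to each $0<|k|\le m$. The modes with $|k|>1$ have $|k|^2\ge2$. Hence, for $(T-1)N^2\le n\le TN^2$,
\[ \sqrt{Q(\eta(n))}\le e^{-\gamma(T-1)}y+3e^{-2\gamma(T-1)}\sqrt\theta . \]
Now apply Lemma \ref{smooth} to $K^{(T-1)N^2}f$ with $\theta'=18e^{4\gamma}(e^{-2\gamma T}y^2+e^{-4\gamma T}\theta)$, and discard the exceptional set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
\emph{Upper bound.} Fix a large $T$, and start from any configuration. By \eqref{crude}, after $\lceil N^2\sqrt{\log N}\rceil$ steps the entropy is $o(N^d)$. By Markov's inequality, discarding a mass $o(1)$ leaves a function of level $\theta_0$.

Given a function of level $\theta$, restrict it to $\{Y\le2\sqrt\theta\}$, which costs a negligible mass by \eqref{net}. Lemma \ref{step} then multiplies the level by $5C_*e^{-2\gamma T}$ in $TN^2$ steps. After at most
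\[ 1+\frac{d\log N}{2\gamma T-\log(5C_*)} \]
repetitions, the level is below $N^{\delta-d}$. The total mass discarded is $o(1)$. The remaining function, once normalized, has entropy at most $N^\delta+1$. By \eqref{crude} and Pinsker's inequality, it is within $o(1)$ of uniform after $C\delta N^2\log N$ further steps, with $C$ independent of $\delta$. Therefore
\[ \limsup_{N\to\infty}\frac{n_{\rm mix}(\eps)}{N^2\log N}\le\frac{dT}{2\gamma T-\log(5C_*)}+C\delta . \]
Letting $T\to\infty$ and $\delta\to0$ gives the bound $d/(2\gamma)$.

\emph{Lower bound.} Let $A=\{x:\cos(2\pi x_1/N)>0\}$. Start from the uniform measure conditioned to have $\lfloor(\rho_N+N^{-\delta})|A|\rfloor$ particles in $A$. By \eqref{binom}, its density is at most $\exp(CN^{d-2\delta})$. The modes with $|k|=1$ have means $O(N^{-\delta})$ and variances $O(N^{-d})$, and the mean of $X_{e_1}$ has modulus of order $N^{-\delta}$. Discarding a mass $o(1)$ therefore leaves a function $f_0$ that satisfies the case $l=0$ of
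\begin{equation}\label{inv}
f_l\le\exp(B_1N^dY^2),\qquad\operatorname{supp}f_l\subset\{y_l\le Y\le CN^{-\delta}\},\qquad y_l=cN^{-\delta}(e^{-\gamma T}/4)^l .
\end{equation}
Here $B_1\ge33C_*$ is a constant independent of $T$. Take $T$ so large that $B_1e^{-2\gamma T}\le1$.

Assume \eqref{inv} and $y_l\ge N^{(\delta-d)/2}$. Split $f_l$ into $O(\log N)$ pieces, supported in sets $\{y/2<Y\le y\}$ with dyadic $y$. Such a piece has level $\theta=B_1y^2\le CN^{-2\delta}$. Evolve it for $TN^2$ steps, and apply Lemma \ref{step} and part (i). After discarding a mass at most $2(\log N)^{-3}$, the result has level $2C_*e^{-2\gamma T}y^2$ and is supported in
\[ \{\tfrac14e^{-\gamma T}y\le Y\le\tfrac54e^{-\gamma T}y\}. \]
So it is at most $\exp(32C_*N^dY^2)$. Let $f_{l+1}$ be the sum of these results. Since $N^dY^2\gg\log\log N$ on its support, $f_{l+1}$ satisfies \eqref{inv}. Also $f_{l+1}\le K^{TN^2}f_l$, and the mass lost is $O((\log N)^{-2})$.

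We can repeat this
\[ \frac{(d-3\delta)\log N}{2(\gamma T+\log4)}-O(1) \]
times. At the end, $Y\ge N^{(\delta-d)/2}$ with probability $1-o(1)$. Under the uniform measure this event has probability $o(1)$, since $\av{Y^2}=O(N^{-d})$. So the total variation distance tends to $1$. By convexity the same holds for some initial configuration. The distance is nonincreasing in time, so
\[ \liminf_{N\to\infty}\frac{n_{\rm mix}(\eps)}{N^2\log N}\ge\frac{(d-3\delta)T}{2(\gamma T+\log4)}. \]
Again let $T\to\infty$ and $\delta\to0$.
\end{proof}

\paragraph{Step 5: dependence on the potential and the interaction.}
\begin{proof}[Proof of Theorem \ref{main}(iii)]
Write $j=j_1$ and $e=e_1$. The total current commutes with the hopping term, so that term contributes $0$ to $\cL j$ in $\cH$. The diagonal part of $H$ contributes
\[ h_{b_1}\Big[v(e)-v(0)+\lambda\sum_{y\sim e,\,y\ne0}n_y-\lambda\sum_{y\sim0,\,y\ne e}n_y\Big], \]
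where $\sim$ denotes adjacency. The two sums run over disjoint sets of $2d-1$ sites. Hence $\|\cL j\|_\cH^2=\chi\Delta/2$.

Taking $\varphi=0$ in \eqref{D} gives $2\chi D\le\|Wj\|_\cH^2\le t^2\chi/2$. The last inequality is strict unless $\alpha_sj=j$ in $\cH$ for all $s\in[0,t]$, that is, unless $\Delta=0$. If $\Delta=0$, then $Wj=tj$ is orthogonal to every $W\cL\varphi$, so $D=t^2/4$.

Taylor's formula for the even function $(j,\alpha_sj)$ gives
\[ \|Wj\|_\cH^2=t^2\|j\|_\cH^2-\frac{t^4}{12}\|\cL j\|_\cH^2+O(t^6). \]
It remains to show that the infimum over $\varphi$ lowers this by only $O(t^6)$. Write
\[ W_2j=\frac{t^2}2j+\frac{t^3}6\cL j+t^4B_t, \]
where $B_t$ is a bounded family. Let $\xi=\xi^{0,\varphi}$, so that $\xi[B]=(\varphi,\cP\cL B)$ by \eqref{pair}. Now $\cP\cL j=\frac12(n_0-n_e)$ vanishes in $\cH$. Also $\cP\cL^2j=0$, because $\cL^2j$ is self-adjoint and odd under complex conjugation. By \eqref{sym} and Lemma \ref{ell},
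\[ |(W\cL\varphi,Wj)|=2t^4|\xi[B_t]|\le Ct^3\|W\cL\varphi\|_\cH . \]
Thus $\|W(j+\cL\varphi)\|_\cH^2\ge\|Wj\|_\cH^2-C^2t^6$ for every $\varphi$. Dividing by $2\chi$ finishes the proof of Theorem \ref{main}.
\end{proof}

Part (iii) shows how far the universality found in \cite{Y} extends. If the thermodynamic limit is taken first and the Zeno limit afterwards, then $D/t^2\to1/4$, and the mixing time of the SSEP is recovered. At any regular interval, however, a nonconstant potential or a nonzero interaction makes the system forget its initial state strictly later than the SSEP with rate $t^2/4$.

The positivity of $D$ also has a physical meaning. In one dimension, Lemma \ref{regular}(c) allows any interval and any bounded potential, provided that the interaction is weak enough. This includes potentials for which all one-particle states are localized. However rarely the measurements are made, they restore diffusion.

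\section{Discussion and outlook}
We have determined the diffusion constant and the mixing time of the outcomes of configuration measurements without taking the Zeno limit. The measurement enters through Lemma \ref{key}. Once the entropy it produces is known to control the Dirichlet form of the SSEP, classical functional inequalities apply, although the chain has no local jump rates.

Some questions remain open. We have not shown that every interval is regular, and for $d\ge2$ with strong interaction we cover only $t<t_0$. Our approximation of the current comes with no rate, so it gives neither the width of the cutoff window nor its profile. It would also be interesting to find the behaviour of $D$ as $t\to\infty$, where \eqref{D} should distinguish ballistic, diffusive and localized Hamiltonians.

\end{document}
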